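\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=30truemm]{geometry}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\O{\mathcal O}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Weak factorization for noncompact manifolds]{On weak factorization of bimeromorphic maps between noncompact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bimeromorphic map between complex manifolds, compact or not, factors into a locally finite well-ordered family of blow-ups and blow-downs with smooth centers.
In dimension $n$ the length can be taken less than $\omega^{n}$.
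We also show that transfinite lengths are unavoidable: for every $n\geq 3$, some modification of $\C^{n}$ cannot be reached from $\C^{n}$ by an ordinary infinite sequence of such steps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the weak factorization problem for complex manifolds that need not be compact.
By Abramovich, Karu, Matsuki and W{\l}odarczyk (\cite{akmw}, \cite{wlodarczyk}), a birational map between smooth complete varieties in characteristic zero is a composite of blow-ups and blow-downs with smooth centers.
The same holds for bimeromorphic maps between compact complex manifolds (\cite[Theorem 0.3.1]{akmw}).
Abramovich and Temkin \cite{at} proved the theorem for noetherian quasi-excellent regular schemes over $\Q$, and deduced it for germs of complex manifolds along compact semianalytic sets.

To our knowledge, the noncompact case has remained open, even for modifications of $\C^{3}$.
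Here infinitely many steps may be needed, and the reduction to the blow-up of a single ideal uses compactness (\cite[Section 1.6]{at}).
Nor can one simply exhaust the manifold by compact sets.
The factorization in \cite{at} is shown there to be functorial only for \emph{surjective} regular morphisms (see \cite[Section 1.5]{at}), so it does not provide compatibility under restriction.

The answer depends on what is allowed as an infinite composition.
With sequences indexed by the natural numbers the statement is false, and with sequences indexed by countable ordinals it is true.
A \emph{weak factorization} is a locally finite family of blow-ups and blow-downs with smooth centers, indexed by an ordinal called its \emph{length}.
Definition \ref{defn--factorization} gives the details.
We write $\omega$ for the first infinite ordinal.

\begin{thm}[cf.~{\cite[Theorems 0.1.1 and 0.3.1]{akmw}}]\label{thm--main}
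Let $\phi\colon X_{1}\dashrightarrow X_{2}$ be a bimeromorphic map between complex manifolds of dimension $n$, and let $U\subset X_{1}$ be an open subset that $\phi$ maps isomorphically onto an open subset of $X_{2}$.
Then there exist a complex manifold $Y$ and modifications $\pi_{i}\colon Y\to X_{i}$ with $\phi=\pi_{2}\circ\pi_{1}^{-1}$, together with weak factorizations
$$X_{1}\dashrightarrow\cdots\dashrightarrow Y\quad\text{over }X_{1},\qquad Y\dashrightarrow\cdots\dashrightarrow X_{2}\quad\text{over }X_{2},$$
such that
\begin{enumerate}[(1)]
\item all the centers are disjoint from $U$,
\item the sum of the two lengths is less than $\omega^{n}$, and
\item every manifold in the first (resp.~second) factorization is projective over every relatively compact open subset of $X_{1}$ (resp.~$X_{2}$).
\end{enumerate}
\end{thm}

No projectivity or K\"ahler assumption is made on $X_{1}$, $X_{2}$ or $\phi$.

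\begin{cor}\label{cor--resolutions}
Let $W$ be a reduced and irreducible complex space, and let $X_{1}\to W$ and $X_{2}\to W$ be resolutions of singularities that are isomorphisms over the smooth locus.
Then $X_{1}$ and $X_{2}$ are connected as in Theorem \ref{thm--main} through resolutions of $W$, with all the centers lying over the singular locus of $W$.
\end{cor}

\begin{thm}\label{thm--length}
Let $d\geq 1$ and $n\geq 3d$.
Then there is a modification $X\to\C^{n}$ from a complex manifold such that every weak factorization from $\C^{n}$ to $X$ has length greater than $\omega\cdot d$.
In particular, for every $n\geq 3$ there is a smooth modification of $\C^{n}$ that is not the limit of any locally finite sequence
$$\C^{n}=V_{0}\dashrightarrow V_{1}\dashrightarrow V_{2}\dashrightarrow\cdots$$
of blow-ups and blow-downs with smooth centers.
\end{thm}

In Theorem \ref{thm--length} the centers are arbitrary.
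They may have infinitely many components, and they may meet the locus where $X\to\C^{n}$ is an isomorphism.

To prove Theorem \ref{thm--main}, we apply the theorem of Abramovich and Temkin only over the local rings at the generic points of the locus where the map is not an isomorphism.
The transition maps between these rings are faithfully flat, so the local factorizations glue.
We extend them over the whole manifold and repair the errors, which lie over subsets of smaller dimension, by induction.
The passage from schemes to analytic spaces through Stein compact sets follows \cite[Section 5]{temkin-nonembedded} and \cite{at}.
Localizing at generic points and extending ideals is the method by which Temkin \cite{temkin-qe} resolved the singularities of quasi-excellent schemes.

Section \ref{sec2} contains the proofs of Theorem \ref{thm--main} and Corollary \ref{cor--resolutions}.
Theorem \ref{thm--length} is proved in Section \ref{sec3}.

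\section{Weak factorization in noncompact setting}\label{sec2}

We work with Hausdorff complex spaces having a countable base.
Manifolds are connected.
Centers of blow-ups are nowhere dense, and they may be empty or disconnected.
The graph of a bimeromorphic map is required to be proper over both factors.
Analytic subsets are closed, and $\dim\emptyset=-1$.
In this section $S$ denotes a complex manifold.

\begin{defn}[Modifications]
A \emph{modification} of $S$ is a proper bimeromorphic morphism $V\to S$ from a reduced and irreducible complex space.
It is called \emph{smooth} if $V$ is a manifold, and \emph{compactly projective} if it is projective over every relatively compact open subset of $S$.

Two modifications $V$ and $V'$ \emph{agree over} an open subset $\Omega\subset S$ if the induced map $V\dashrightarrow V'$ is an isomorphism over $\Omega$.
We denote by $\Delta(V,V')$ the complement of the largest such $\Omega$.
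This is a nowhere dense analytic subset of $S$, as one sees by applying Remmert's proper mapping theorem to the two projections of the graph.
Since $S$ is normal, $\Delta(V,S)$ has codimension at least two.
\end{defn}

If $V$ and $V'$ are compactly projective, then so is the graph of $V\dashrightarrow V'$.
So is any modification of $V$ that is projective over the relatively compact open subsets of $V$.

\begin{defn}[Weak factorization]\label{defn--factorization}
Let $\alpha$ be a countable ordinal.
A \emph{weak factorization over $S$ of length $\alpha$ from $V_{0}$ to $V_{\alpha}$} is a family $(V_{\beta})_{\beta\leq\alpha}$ of smooth modifications of $S$ with the following properties.
\begin{itemize}
\item[(F1)]
For every $\beta<\alpha$, one of $V_{\beta}$ and $V_{\beta+1}$ is the blow-up of the other along a closed submanifold $Z_{\beta}$.
\item[(F2)]
The images of the $Z_{\beta}$ in $S$ form a locally finite family.
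\item[(F3)]
If $\beta\leq\alpha$ is a limit ordinal, then every point of $S$ has a neighborhood over which $V_{\beta}$ agrees with $V_{\gamma}$ for all sufficiently large $\gamma<\beta$.
\end{itemize}
It is \emph{supported on} a closed subset $A\subset S$ if every $Z_{\beta}$ lies over $A$.
\end{defn}

\begin{rem}\label{rem--concatenation}
By transfinite induction, $V_{\beta}$ and $V_{\beta'}$ agree over any open subset that misses the images of all $Z_{\gamma}$ with $\beta\leq\gamma<\beta'$.
Hence, over a relatively compact open subset of $S$, we get a finite weak factorization in the usual sense by deleting the trivial steps.

Weak factorizations can be concatenated, and the lengths add.
We also need infinite concatenations.
Suppose that for every integer $i\geq0$ we have a weak factorization of positive length from $M_{i}$ to $M_{i+1}$ supported on $T_{i}$, and that $(T_{i})_{i}$ is locally finite.
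Let $M_{\infty}$ be a smooth modification that, locally on $S$, agrees with $M_{i}$ for all large $i$.
Then the concatenation is a weak factorization from $M_{0}$ to $M_{\infty}$.
Indeed, (F2) is clear, and (F3) at the last index follows from the previous paragraph.
\end{rem}

Our proof uses three known theorems.

\begin{thm}[{\cite[Theorem 1.3.3 (1)]{at}, with empty boundary}]\label{thm--at}
To every noetherian quasi-excellent regular integral $\Q$-scheme $X$ and every nonzero coherent ideal $I$ such that $\Bl_{I}X$ is regular, one can assign coherent ideals
$I=J_{0},J_{1},\dots,J_{l}=\O_{X}$ and regular schemes $Z_{1},\dots,Z_{l}$ with the following properties.
\begin{enumerate}[(i)]
\item
Each $J_{i}$ is trivial outside $V(I)$, and $V_{i}:=\Bl_{J_{i}}X$ is regular.
\item
$Z_{i}$ is a closed subscheme of one of $V_{i-1}$ and $V_{i}$ lying over $V(I)$, and its blow-up is the other one.
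\item
If $X'\to X$ is regular and surjective, then the data assigned to $(X',I\O_{X'})$ are the pullbacks of those assigned to $(X,I)$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorems 1.1.6, 1.1.9 and 1.1.13]{temkin-embedded}, see also \cite{bm}}]\label{thm--resolution}
To every reduced complex space $V$ one can assign a resolution $\Res(V)\to V$ that is an isomorphism over the smooth locus.
To every complex manifold $M$ with a nowhere dense reduced closed subspace $Z$ one can assign a smooth modification $\Res(M,Z)\to M$ that is an isomorphism outside the singular locus of $Z$ and in which the strict transform of $Z$ is smooth.
Both assignments commute with restriction to open subsets, and both morphisms are finite composites of blow-ups over relatively compact open subsets.
\end{thm}

\begin{thm}[{\cite[Corollary 2]{hironaka}}]\label{thm--chow}
For every modification $V\to S$, there is a compactly projective modification $S'\to S$ that factors through $V$ and is an isomorphism outside $\Delta(V,S)$.
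\end{thm}

Hironaka obtains $S'$ by a locally finite succession of blow-ups.
For the fact that their centers lie over $\Delta(V,S)$, see \cite[Section 1.2]{akmw}.

We next recall some facts about Stein compact sets from \cite[Appendices B and C]{at}.
By a \emph{polydisc} we mean a compact polydisc $K$ of positive radii in a coordinate chart of $S$.
The ring $\O(K)$ of germs of holomorphic functions along $K$ is an excellent regular domain whose maximal ideals correspond to the points of $K$.
The homomorphisms $\O(K)\to\O_{S,x}$ for $x\in K$, and $\O(K)\to\O(K')$ for polydiscs $K'\subset K$, are regular.

By GAGA, a compactly projective modification $V\to S$ is, over a neighborhood of $K$, the analytification of a unique projective $\O(K)$-scheme $V_{K}$.
We have $V_{K'}=V_{K}\otimes_{\O(K)}\O(K')$.
Morphisms and coherent ideals are algebraized in the same way.
This is compatible with blow-ups, images, reducedness and singular loci.
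For an analytic subset $T\subset S$, we write $T_{K}$ for the corresponding reduced closed subscheme of $\Spec\O(K)$.

\begin{defn}[Generic points]
Let $A\subsetneq S$ be a nonempty analytic subset.
A \emph{generic point of $A$} is a pair $\eta=(K,\mathfrak p)$ of a polydisc $K$ and the generic point $\mathfrak p$ of an irreducible component of $A_{K}$.
We put $\O_{\eta}:=\O(K)_{\mathfrak p}$.
For a compactly projective modification $V$, we put $V_{\eta}:=V_{K}\otimes_{\O(K)}\O_{\eta}$.
Each polydisc carries only finitely many generic points.

A generic point $\eta'=(K',\mathfrak p')$ \emph{refines} $\eta$ if $K'\subset K$ and $\mathfrak p'$ lies over $\mathfrak p$.
Then $\O_{\eta}\to\O_{\eta'}$ is a regular local homomorphism.
Therefore
\begin{equation}\label{eq--surjective}
V_{\eta'}\to V_{\eta}\ \text{ is regular and surjective.}
\end{equation}
If $K'\subset K$, then $A_{K'}$ is the flat pullback of $A_{K}$, so every generic point on $K'$ refines one on $K$.

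A \emph{generic ideal on $V$ along $A$} is a family of coherent ideals $J_{\eta}\subset\O_{V_{\eta}}$, indexed by the generic points of $A$, such that
\begin{itemize}
\item $J_{\eta}$ is trivial outside the closed fiber of $V_{\eta}\to\Spec\O_{\eta}$, and
\item $J_{\eta'}=J_{\eta}\O_{V_{\eta'}}$ whenever $\eta'$ refines $\eta$.
\end{itemize}
\end{defn}

In the next three lemmas we fix such a subset $A$.

\begin{lem}\label{lem--generic}
Let $\eta=(K,\mathfrak p)$ be a generic point of $A$.
Then there is a unique irreducible component $B$ of $A$ with $\mathfrak p\in B_{K}$, and the following hold.
\begin{enumerate}[(1)]
\item For an analytic subset $T\subset S$, we have $\mathfrak p\in T_{K}$ if and only if $B\subset T$.
\item For compactly projective modifications $V$ and $V'$, the map $V_{\eta}\dashrightarrow V'_{\eta}$ is an isomorphism if and only if $B\not\subset\Delta(V,V')$.
\end{enumerate}
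\end{lem}

\begin{proof}
Only finitely many components of $A$ meet $K$.
Hence $\mathfrak p\in B_{K}$ for some component $B$, and $\mathfrak p$ is minimal over the ideal of $B_{K}$.
If $B\subset T$, then $\mathfrak p\in T_{K}$.
Conversely, suppose that $\mathfrak p\in T_{K}$.
Take $x\in K$ whose maximal ideal contains $\mathfrak p$, and take a prime of $\O_{S,x}$ minimal over $\mathfrak p\O_{S,x}$.
By flatness this prime lies over $\mathfrak p$, and thus it is minimal over the ideal of the germ $(B,x)$.
So $T$ contains a local branch of $B$, and $B\subset T$ because $B$ is irreducible.
This proves (1).
Taking another component of $A$ for $T$, we see that $B$ is unique.

By GAGA, $\Delta(V,V')_{K}$ is the closed subset over which $V_{K}\dashrightarrow V'_{K}$ is not an isomorphism.
Thus (2) follows from (1).
\end{proof}

We say that $\eta$ \emph{belongs to} $B$.
This is preserved by refinement.
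Every component of $A$ has a generic point belonging to it, as we see by taking a small polydisc that meets no other component.
Consequently,
\begin{equation}\label{eq--drop}
\Delta(V,V')\subset A\ \text{ and }\ V_{\eta}=V'_{\eta}\ \text{ for all }\eta
\quad\Longrightarrow\quad\dim\Delta(V,V')<\dim A.
\end{equation}

\begin{lem}\label{lem--extension}
Let $V$ be a compactly projective modification, and let $(J_{\eta})$ be a generic ideal on $V$ along $A$.
Then there is a coherent ideal $J\subset\O_{V}$ that is trivial over $S\setminus A$ and induces $J_{\eta}$ on every $V_{\eta}$.
Over the interior of a polydisc $K$, it depends only on the $J_{\eta}$ with $\eta$ on $K$.
If every $J_{\eta}$ is radical, then so is $J$.
\end{lem}

\begin{proof}
For a polydisc $K$, let $Z_{K}\subset V_{K}$ be the scheme-theoretic image of $\bigsqcup_{\eta}V(J_{\eta})$, where $\eta$ runs over the generic points on $K$.
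It is the unique closed subscheme such that
\begin{enumerate}[(a)]
\item its restriction to $V_{\eta}$ is $V(J_{\eta})$ for every $\eta$ on $K$, and
\item each of its associated points lies over a generic point of $A_{K}$.
\end{enumerate}
In (a) we use that $V(J_{\eta})$ lies in the closed fiber, so that its closure does not meet $V_{\xi}$ for any other generic point $\xi$ on $K$.

Let $K'\subset K$ be a polydisc, and put $Z':=Z_{K}\otimes_{\O(K)}\O(K')$.
We show that $Z'=Z_{K'}$.
Condition (a) holds for $Z'$ by the compatibility of the $J_{\eta}$.
By flatness and \cite[Theorem 23.2]{matsumura}, an associated point $z'$ of $Z'$ lies over an associated point $z$ of $Z_{K}$, and it is an associated point of the fiber over $z$.
Let $\mathfrak p$ be the image of $z$ in $\Spec\O(K)$.
That fiber is the spectrum of
$$\kappa(z)\otimes_{\kappa(\mathfrak p)}F,\qquad\text{where } F:=\kappa(\mathfrak p)\otimes_{\O(K)}\O(K').$$
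It is flat over $F$, so $z'$ lies over an associated prime of $F$.
The ring $F$ is regular, and therefore this prime is minimal.
Since $\mathfrak p$ is a generic point of $A_{K}$, the minimal primes of $F$ are generic points of $A_{K'}$.
Hence (b) holds for $Z'$, and $Z'=Z_{K'}$.

It follows that the analytifications of the $Z_{K}$ over the interiors of the polydiscs agree on overlaps.
They define a closed subspace of $V$ lying over $A$, and we take $J$ to be its ideal.
If every $V(J_{\eta})$ is reduced, then every $Z_{K}$ is reduced.
\end{proof}

We call $J$ the \emph{extension} of $(J_{\eta})$.

\begin{lem}\label{lem--ideal}
Let $g\colon Y\to X$ be a morphism over $S$ between smooth compactly projective modifications, and suppose that $\Delta(X,Y)\subset A$.
Then there is a generic ideal $(I_{\eta})$ on $X$ along $A$ such that $Y_{\eta}=\Bl_{I_{\eta}}X_{\eta}$ for every $\eta$.
\end{lem}

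\begin{proof}
Fix an irreducible component $B$ of $A$ and a point $b\in B$.
Let $E_{1},\dots,E_{r}$ be the $g$-exceptional prime divisors on $Y$ that meet the compact fiber $Y_{b}$.
The normalization of $E_{j}$ is connected, so the preimage of $Y_{b}$ in it is contained in a connected compact subset.
Choose a relatively compact open subset $\Omega\subset S$ that contains $b$ and the images of these $r$ compact sets.
We write $Y_{\Omega}$ for the preimage of $\Omega$.
Then exactly one irreducible component $E'_{j}$ of $E_{j}\cap Y_{\Omega}$ meets $Y_{b}$.

Let $L$ be a line bundle on $Y_{\Omega}$ that is ample over $\Omega$.
Since $X$ is a manifold, the reflexive hull $N$ of $g_{*}L$ is invertible.
We have $L\otimes g^{*}N^{-1}\cong\O(-G')$ for a $g$-exceptional divisor $G'$ on $Y_{\Omega}$.
Let $a_{j}$ be the coefficient of $E'_{j}$ in $G'$, and put $G:=\sum_{j}a_{j}E_{j}$.
This is a divisor on the whole of $Y$, and it equals $G'$ near $Y_{b}$.
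Thus $-G$ is $g$-ample over a neighborhood of $b$.

For $m>0$, the sheaf $I_{B}:=g_{*}\O_{Y}(-mG)$ is a coherent ideal on $X$, and it is trivial over $S\setminus A$.
Take $m$ such that $\bigoplus_{k\geq0}g_{*}\O_{Y}(-kmG)$ is generated in degree one over a neighborhood of $b$.
Then $Y$ and $\Bl_{I_{B}}X$ agree near $b$, so $B\not\subset\Delta(Y,\Bl_{I_{B}}X)$.
For every $\eta$ belonging to $B$, let $I_{\eta}$ be the ideal induced by $I_{B}$.
By Lemma \ref{lem--generic} (2), we have $Y_{\eta}=\Bl_{I_{\eta}}X_{\eta}$.
The ideal $I_{\eta}$ is trivial outside the closed fiber, because $A_{K}$ meets $\Spec\O_{\eta}$ only in the closed point.
Doing this for every $B$, we obtain the required generic ideal.
\end{proof}

The induction is carried out in the next lemma.
The reverse of a well-ordered family need not be well-ordered, so it matters that the hypothesis is symmetric in $X$ and $X'$.

\begin{lem}\label{lem--induction}
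Let $d\geq-1$, and let $X$ and $X'$ be smooth compactly projective modifications of $S$ with $\dim\Delta(X,X')\leq d$.
Then there is a weak factorization over $S$ from $X$ to $X'$ that is supported on $\Delta(X,X')$, consists of compactly projective modifications, and has length at most $\omega^{d+1}\cdot3$.
\end{lem}

\begin{proof}
We put $A:=\Delta(X,X')$ and use induction on $d$.
If $A=\emptyset$, then we take the factorization of length zero.
So we assume that $A\neq\emptyset$, and we put $\alpha:=\omega^{d}\cdot3$.

Let $Y$ be the resolution, given by Theorem \ref{thm--resolution}, of the graph of $X\dashrightarrow X'$.
It is compactly projective, and it agrees with $X$ and $X'$ outside $A$.
We will construct factorizations from $X$ to $Y$ and from $Y$ to $X'$.
To treat both at once, we let $(R,P,P')$ be either $(X,X,Y)$ or $(X',Y,X')$.
Thus $Y\to R$ is a morphism, and we want to go from $P$ to $P'$.

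\smallskip
\noindent\emph{Step 1. Factorization at the generic points.}
By Lemma \ref{lem--ideal}, there is a generic ideal $(I_{\eta})$ on $R$ along $A$ with $Y_{\eta}=\Bl_{I_{\eta}}R_{\eta}$.
We apply Theorem \ref{thm--at} to every $(R_{\eta},I_{\eta})$ and read the result in the direction from $P_{\eta}$ to $P'_{\eta}$.
We replace each step by a blow-up followed by a blow-down, one of which has empty center, and we continue with trivial steps after reaching $P'_{\eta}$.
This gives ideals $J_{i,\eta}$, regular schemes $V_{i,\eta}=\Bl_{J_{i,\eta}}R_{\eta}$ and regular centers $Z_{i,\eta}$ for all integers $i\geq0$, with the following properties.
\begin{itemize}
\item $V_{0,\eta}=P_{\eta}$.
\item If $i$ is even, then $Z_{i,\eta}\subset V_{i,\eta}$ and its blow-up is $V_{i+1,\eta}$.
\item If $i$ is odd, then $Z_{i,\eta}\subset V_{i+1,\eta}$ and its blow-up is $V_{i,\eta}$.
\item For all large $i$, depending on $\eta$, the center $Z_{i,\eta}$ is empty and $J_{i,\eta}$ is a fixed ideal $J_{\infty,\eta}$ whose blow-up is $P'_{\eta}$.
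\end{itemize}
All the ideals are trivial outside the closed fibers, and all the centers lie in the closed fibers.
By \eqref{eq--surjective} and Theorem \ref{thm--at} (iii), these data are compatible with refinement.
In particular, $(J_{i,\eta})_{\eta}$ is a generic ideal on $R$ for $0\leq i\leq\infty$.

\smallskip
\noindent\emph{Step 2. Extension of each step.}
Let $J_{i}$ be the extension of $(J_{i,\eta})_{\eta}$, and put
$$W_{i}:=\Res(\Bl_{J_{i}}R)\qquad(0\leq i\leq\infty).$$
This is a smooth compactly projective modification that agrees with $R$ outside $A$.
Since $V_{i,\eta}$ is regular, the image in $S$ of the singular locus of $\Bl_{J_{i}}R$ contains no component of $A$.
By Lemma \ref{lem--generic}, we get $(W_{i})_{\eta}=V_{i,\eta}$ for all $\eta$, where $V_{\infty,\eta}:=P'_{\eta}$.

For finite $i$, let $i^{*}$ be the even number among $i$ and $i+1$.
The ideals of the $Z_{i,\eta}$ form a generic ideal on $W_{i^{*}}$.
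Its extension defines a reduced closed subspace $Z_{i}\subset W_{i^{*}}$ lying over $A$.
Put $N_{i}:=\Res(W_{i^{*}},Z_{i})$, and let $C_{i}\subset N_{i}$ be the strict transform of $Z_{i}$.
Then $C_{i}$ is a closed submanifold lying over $A$.
Since $Z_{i,\eta}$ is regular, we see as above that $(N_{i})_{\eta}=V_{i^{*},\eta}$ and that $C_{i}$ induces $Z_{i,\eta}$.
We define
$$(M_{i}^{-},M_{i}^{+}):=
\begin{cases}
(N_{i},\ \Bl_{C_{i}}N_{i})&\text{if $i$ is even,}\\
(\Bl_{C_{i}}N_{i},\ N_{i})&\text{if $i$ is odd.}
\end{cases}$$
The map $M_{i}^{-}\dashrightarrow M_{i}^{+}$ is a single blow-up or blow-down with smooth center.
Both $M_{i}^{\pm}$ are smooth and compactly projective, they agree with $R$ outside $A$, and
$$(M_{i}^{-})_{\eta}=V_{i,\eta},\qquad(M_{i}^{+})_{\eta}=V_{i+1,\eta}\qquad\text{for all }\eta.$$

\smallskip
\noindent\emph{Step 3. Connecting the steps.}
By \eqref{eq--drop}, each of the subsets
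$$\Delta(P,M_{0}^{-}),\qquad\Delta(M_{i}^{+},M_{i+1}^{-})\quad(i\geq0),\qquad\Delta(W_{\infty},P')$$
of $A$ has dimension at most $d-1$.
The induction hypothesis gives weak factorizations from $P$ to $M_{0}^{-}$, from $M_{i}^{+}$ to $M_{i+1}^{-}$, and from $W_{\infty}$ to $P'$.
Each is supported on the corresponding subset and has length at most $\alpha$.

Let $K$ be a polydisc.
It carries only finitely many generic points.
Hence there is $i_{K}$ such that $Z_{i,\eta}=\emptyset$ and $J_{i,\eta}=J_{\infty,\eta}$ for all $i\geq i_{K}$ and all $\eta$ on $K$.
The constructions in Lemma \ref{lem--extension} and Theorem \ref{thm--resolution} are local.
So, over the interior of $K$ and for $i\geq i_{K}$, the center $C_{i}$ is empty and $M_{i}^{-}=M_{i}^{+}=W_{\infty}$.
Therefore the images of the $C_{i}$ and the sets $\Delta(M_{i}^{+},M_{i+1}^{-})$ form locally finite families.
By Remark \ref{rem--concatenation}, the concatenation
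$$P\dashrightarrow M_{0}^{-}\dashrightarrow M_{0}^{+}\dashrightarrow M_{1}^{-}\dashrightarrow M_{1}^{+}\dashrightarrow\cdots\ W_{\infty}\dashrightarrow P'$$
is a weak factorization.
It is supported on $A$ and consists of compactly projective modifications.
Its length is at most
$$\alpha+(1+\alpha)\cdot\omega+\alpha=\omega^{d+1}+\alpha.$$

Joining the factorizations from $X$ to $Y$ and from $Y$ to $X'$, we get one of length at most $\omega^{d+1}\cdot2+\alpha\leq\omega^{d+1}\cdot3$.
\end{proof}

It remains to remove the projectivity assumption.
For this we follow the reduction in \cite[Section 1.3]{akmw}.

\begin{proof}[Proof of Theorem \ref{thm--main}]
We may assume $n\geq2$, since otherwise $\phi$ is an isomorphism.
We identify $U$ with $\phi(U)$.
The graph $\Gamma$ of $\phi$ is a modification of both $X_{1}$ and $X_{2}$, and it is an isomorphism over $U$ in both cases.
By Theorem \ref{thm--chow}, there is a compactly projective modification $X_{1}'\to X_{1}$ that factors through $\Gamma$ and is an isomorphism over $U$.
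Applying Theorem \ref{thm--chow} to $X_{1}'\to X_{2}$ and then Theorem \ref{thm--resolution}, we get a smooth compactly projective modification $Y\to X_{2}$ that factors through $X_{1}'$ and is an isomorphism over $U$.

Every relatively compact open subset of $X_{1}'$ lies over a relatively compact open subset of $X_{2}$, so $Y\to X_{1}'$ is projective over it.
Hence $Y\to X_{1}$ is also compactly projective.
For $i=1,2$, the subset $\Delta(X_{i},Y)\subset X_{i}$ is disjoint from $U$ and has dimension at most $n-2$.
We apply Lemma \ref{lem--induction} to $(X_{1},Y)$ over $S=X_{1}$ and to $(Y,X_{2})$ over $S=X_{2}$.
The resulting factorizations satisfy (1) and (3), and the sum of their lengths is at most $\omega^{n-1}\cdot6<\omega^{n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--resolutions}]
Apply Theorem \ref{thm--main} with $U$ the preimage of the smooth locus of $W$.
Every intermediate manifold is a modification of $X_{1}$ or $X_{2}$, and hence a resolution of $W$.
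\end{proof}

\begin{rem}
As in \cite[Theorem 0.1.1]{akmw}, the centers can be made connected.
The components of a center form a countable locally finite family, so we may blow them up or down one at a time.
This replaces each step by at most $\omega$ steps, and the total length stays below $\omega^{n+1}$.
\end{rem}

\section{Length of factorization}\label{sec3}

We now turn to Theorem \ref{thm--length}.
Holomorphic functions on manifolds are bimeromorphic invariants, so every manifold with a bimeromorphic map to $\C^{n}$ is a modification of $\C^{n}$.
There is therefore no loss in considering only weak factorizations over $\C^{n}$.
For a modification $V\to\C^{n}$, we write $\Delta(V):=\Delta(V,\C^{n})$.
We will construct an analytic subset of codimension at least two that is not contained in $\Delta(V)$ for any $V$ reached in at most $\omega\cdot d$ steps.

\begin{defn}[Jacobian order]
An \emph{arc} is a germ at $t=0$ of a holomorphic map from $\C$.
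Let $\pi\colon V\to\C^{n}$ be a smooth modification, and let $\gamma$ be an arc in $\C^{n}$.
If $\gamma$ is not contained in $\Delta(V)$, then it has a unique lift $\tilde\gamma$ to $V$.
In this case we put
$$e(V,\gamma):=\operatorname{ord}_{t}\det D\pi(\tilde\gamma(t))<\infty.$$
Otherwise we put $e(V,\gamma):=\infty$.
\end{defn}

We need a standard form of Hensel's lemma.

\begin{lem}[cf.~{\cite[Lemma 3.4]{dl}}]\label{lem--hensel}
Suppose that $e:=e(V,\gamma)$ is finite, and let $\gamma'$ be an arc with $\gamma'\equiv\gamma$ modulo $t^{c}$, where $c>2e$.
Then $e(V,\gamma')=e$, and the lifts of $\gamma$ and $\gamma'$ are congruent modulo $t^{c-e}$.
\end{lem}

\begin{proof}
Take coordinates on $V$ at $\tilde\gamma(0)$.
Write $\gamma'=\gamma+t^{c}\theta$ and $D\pi(\tilde\gamma)^{-1}=t^{-e}M$, with $\theta$ and $M$ holomorphic.
By Taylor's formula, the equation $\pi(\tilde\gamma+t^{c-e}u)=\gamma'$ is equivalent to
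$$u+t^{c-2e}M\,H(t,u)=M\theta,$$
where $H$ is holomorphic near $\{0\}\times\C^{n}$.
The implicit function theorem gives a holomorphic solution $u(t)$.
Since $c-e>e$, the Jacobian of $\pi$ has order $e$ along $\tilde\gamma+t^{c-e}u$.
The fibers of $\pi$ are connected, so a point at which the Jacobian does not vanish does not lie over $\Delta(V)$.
Thus $\gamma'$ is not contained in $\Delta(V)$, and the lemma follows.
\end{proof}

Let $\mathbf e_{1},\dots,\mathbf e_{n}$ be the standard basis of $\C^{n}$, and put $\mathbf e_{0}:=0$ and $c_{j}:=(2n)^{j}$.
Then
\begin{equation}\label{eq--growth}
2(n-1)(c_{1}+\cdots+c_{m-1})<c_{m}\qquad\text{for all }m\geq1.
\end{equation}
For a word $w=(w_{1},\dots,w_{k})\in\{0,1,\dots,n\}^{k}$, we put
$$\sigma_{w}(t):=\sum_{j=1}^{k}t^{c_{j}}\mathbf e_{w_{j}}.$$

\begin{lem}\label{lem--tree}
Let $V_{0}\dashrightarrow\cdots\dashrightarrow V_{k}$ be a weak factorization over $\C^{n}$ of finite length $k\geq1$, and let $x\notin\Delta(V_{0})$.
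Suppose that for every word $w$ of length $k$ we are given an arc
$$\gamma_{w}(t)=x+\sigma_{w}(t)+O(t^{c_{k}+1}).$$
Then some $\gamma_{w}$ is not contained in $\Delta(V_{k})$.
\end{lem}

\begin{proof}
We show by induction on $m\leq k$ that there is a word $w$ with
$$e(V_{m},\gamma_{w})\leq(n-1)(c_{1}+\cdots+c_{m}).$$
For $m=0$, every word will do.
Let $w$ be such a word for $m-1$, and put $e:=e(V_{m-1},\gamma_{w})$ and $c:=c_{m}$.
By \eqref{eq--growth}, we have $c>2e$.
If $V_{m-1}$ is a blow-up of $V_{m}$, then $e(V_{m},\gamma_{w})\leq e$ by the chain rule.
So we may assume that $V_{m}$ is the blow-up of $V_{m-1}$ along a submanifold $Z$.

For $0\leq i\leq n$, let $\gamma^{i}$ be the arc whose word is obtained from $w$ by replacing the $m$-th letter with $i$.
These arcs are congruent to $\gamma_{w}$ modulo $t^{c}$.
By Lemma \ref{lem--hensel}, we have $e(V_{m-1},\gamma^{i})=e$, and the lifts $\tilde\gamma^{i}$ to $V_{m-1}$ are congruent to one another modulo $t^{c-e}$.
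If their common origin is not on $Z$, then $e(V_{m},\gamma^{0})=e$ and we are done.
Otherwise, take coordinates $y_{1},\dots,y_{n}$ there such that $Z\subset\{y_{1}=0\}$.

Let $\Theta$ be the $n\times n$ matrix with columns $\tilde\gamma^{i}-\tilde\gamma^{0}$ for $1\leq i\leq n$, and let $\pi\colon V_{m-1}\to\C^{n}$ be the structure morphism.
We have $\gamma^{i}-\gamma^{0}=t^{c}\mathbf e_{i}+O(t^{c+1})$ and $2(c-e)>c$.
Hence Taylor's formula gives
$$D\pi(\tilde\gamma^{0})\,\Theta=t^{c}\bigl(\mathrm{Id}+O(t)\bigr).$$
It follows that $t^{c}\Theta^{-1}$ is holomorphic.
Since $\Theta\cdot(t^{c}\Theta^{-1})=t^{c}\,\mathrm{Id}$, some entry in the first row of $\Theta$ has order at most $c$.
Therefore $\operatorname{ord}_{t}y_{1}(\tilde\gamma^{i})\leq c$ for some $0\leq i\leq n$, and the ideal $I_{Z}$ of $Z$ has order at most $c$ along this $\tilde\gamma^{i}$.
If $Z$ has codimension $r$ at $\tilde\gamma^{i}(0)$, then
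$$e(V_{m},\gamma^{i})=e+(r-1)\operatorname{ord}_{\tilde\gamma^{i}}I_{Z}\leq e+(n-1)c_{m}.$$
This completes the induction.
\end{proof}

\begin{defn}[Branching maps]
A holomorphic map $g\colon\C\to\C^{n}$ is \emph{branching} if for every $k\geq1$ there are $p_{k}\in\C^{n}$ and points $a_{w}\in\C$, one for each word $w$ of length $k$, such that
\begin{equation}\label{eq--jets}
g(a_{w}+t)=p_{k}+\sigma_{w}(t)+O(t^{c_{k}+1}).
\end{equation}
\end{defn}

\begin{lem}\label{lem--proper}
If $n\geq3d$, then there are branching maps $g_{1},\dots,g_{d}\colon\C\to\C^{n}$ such that
$$G\colon\C^{d}\to\C^{n},\qquad G(z_{1},\dots,z_{d}):=g_{1}(z_{1})+\cdots+g_{d}(z_{d})$$
is proper.
\end{lem}

\begin{proof}
Let $g_{i,j}$ denote the $j$-th coordinate of $g_{i}$, and put $\Lambda_{i}:=\{3i-2,3i-1,3i\}$.
We will construct branching maps $g_{i}$ such that, for all $z\in\C$,
\begin{equation}\label{eq--large}
\mu_{i}(z):=\max_{j\in\Lambda_{i}}|g_{i,j}(z)|\ \geq\ \rho_{i}(z):=|z|+d\max_{j\notin\Lambda_{i}}|g_{i,j}(z)|,
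\end{equation}
where an empty maximum is zero.
This implies the lemma.
Indeed, given $(z_{1},\dots,z_{d})$, choose $i$ such that $\mu:=\mu_{i}(z_{i})$ is largest.
By \eqref{eq--large}, every other summand contributes at most $\mu/d$ to each coordinate in $\Lambda_{i}$.
So some coordinate of $G(z_{1},\dots,z_{d})$ has absolute value at least $\mu/d\geq\max_{j}|z_{j}|/d$.

Fix $i$.
Choose distinct points $a_{w}$, one for each nonempty word, such that $|a_{w}|$ is the length of $w$.
They form a closed discrete subset of $\C$.
Put $p_{k}:=(k+1)\mathbf e_{3i-2}$.
By the interpolation theorem for entire functions, there is a holomorphic map $g_{i}$ satisfying \eqref{eq--jets}.
We will change only $g_{i,3i-1}$ and $g_{i,3i}$, which does not affect $\rho_{i}$.
If $w$ has length $k$, then $\rho_{i}(a_{w})=k$.
Hence the open set $N:=\{|g_{i,3i-2}|>\rho_{i}\}$ contains every $a_{w}$, and \eqref{eq--large} holds on $N$.

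Let $h$ be an entire function that vanishes to order $c_{k}+1$ at $a_{w}$ for each word $w$ of length $k$, and has no other zeros.
For $l\geq0$, put $R_{l}:=\{l\leq|z|\leq l+1\}\setminus N$.
This is a compact set on which $h$ does not vanish.
For $l=0,2,4,\dots$, we choose polynomials $Q_{l}$ successively such that
$$|hQ_{l}|<2^{-l}\ \text{ on }\{|z|\leq l-1\},\qquad
|g_{i,3i-1}+h(Q_{0}+Q_{2}+\cdots+Q_{l})|>\rho_{i}+1\ \text{ on }R_{l}.$$
We may take a large constant for $Q_{0}$, and a high power of $z/(l-\frac12)$ for $Q_{l}$ when $l>0$.
We replace $g_{i,3i-1}$ by the entire function $g_{i,3i-1}+\sum_{l\text{ even}}hQ_{l}$.
This preserves \eqref{eq--jets}, and now $|g_{i,3i-1}|>\rho_{i}$ on $R_{l}$ for every even $l$.
We change $g_{i,3i}$ in the same way, using the odd $l$.
Then \eqref{eq--large} holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--length}]
Let $g_{1},\dots,g_{d}$ and $G$ be as in Lemma \ref{lem--proper}.
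By Remmert's theorem, $A:=G(\C^{d})$ is an analytic subset, and $\dim A\leq d\leq n-2$.
Put $X:=\Res(\Bl_{A}\C^{n})$.
The ideal of $A$ becomes invertible on $X$, whereas on $\C^{n}$ it is not invertible at any point of $A$.
Therefore $A\subset\Delta(X)$.

Suppose that there is a weak factorization $(V_{\beta})$ from $\C^{n}$ to $X$ of length at most $\omega\cdot d$.
After appending trivial steps, we may assume that the length is $\omega\cdot d$.
For $0\leq r\leq d$, put $G_{r}(z_{1},\dots,z_{r}):=g_{1}(z_{1})+\cdots+g_{r}(z_{r})$, so that $G_{0}=0$ and $G_{d}=G$.
We prove by induction on $r$ that
\begin{equation}\label{eq--claim}
q+G_{r}(\C^{r})\not\subset\Delta(V_{\omega\cdot r})\qquad\text{for every }q\in\C^{n}.
\end{equation}
For $r=0$, this holds because $\Delta(V_{0})=\emptyset$.

Let $r\geq1$ and $q\in\C^{n}$.
Put $\beta:=\omega\cdot(r-1)$ and $f:=q+G_{r}$.
Fix $k\geq1$, and let $p_{k}$ and $a_{w}$ be as in \eqref{eq--jets} for $g_{r}$.
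By the induction hypothesis for $q+p_{k}$, there is $z'\in\C^{r-1}$ such that
$$x:=q+p_{k}+G_{r-1}(z')\notin\Delta(V_{\beta}).$$
The arcs $\gamma_{w}(t):=f(z',a_{w}+t)$ satisfy the assumption of Lemma \ref{lem--tree} for the factorization $V_{\beta}\dashrightarrow\cdots\dashrightarrow V_{\beta+k}$.
Hence the analytic subset $f^{-1}(\Delta(V_{\beta+k}))$ is not all of $\C^{r}$, and so it is nowhere dense.
This holds for every $k\geq1$.
By (F3), the modification $V_{\omega\cdot r}$ agrees with $V_{\beta+k}$ over a neighborhood of $f(0)$ when $k$ is large.
Thus $f^{-1}(\Delta(V_{\omega\cdot r}))$ is nowhere dense near $0$, and \eqref{eq--claim} follows.

For $r=d$ and $q=0$, we get $A\not\subset\Delta(X)$, a contradiction.
\end{proof}

\begin{rem}
Theorems \ref{thm--main} and \ref{thm--length} do not determine the optimal length in dimension $n$, and we do not know whether families indexed by $\mathbb Z$ would suffice.
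We also do not assert the normal crossing and functoriality properties that \cite[Theorem 0.3.1]{akmw} provides in the compact case.
\end{rem}

\end{document}
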